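\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\uloc}{\mathrm{ul}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[Universal estimates for damped waves]{Universal estimates for the semilinear damped wave equation with non-decaying data: Sobolev subcritical case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every global solution of $\partial_t^2u-\Delta u+\partial_tu=|u|^p$ on $\R^n$ whose data have uniformly bounded local energy decays like $t^{-1/(p-1)}$, with a constant depending only on $n$ and $p$, provided that $p$ is Sobolev subcritical. The data need not be small, have a sign, or decay in space, and the range of $p$ is optimal. In an exterior domain the same decay holds exactly when there is no positive stationary solution. For the absorbing nonlinearity it holds in every domain. We deduce a Liouville theorem for entire solutions and, on $\R^n$, the diffusion phenomenon for all global solutions. The main tool is a pointwise bound of the solution by maximal functions of itself and of its time derivative.
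\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the problem
\begin{equation}\label{eq:ndw}
\begin{cases}
\partial_t^2u-\Delta u+\partial_tu=\N(u),& t>0,\ x\in\Omega,\\
u=0,& t>0,\ x\in\partial\Omega,\\
u(0,x)=u_0(x),\quad \partial_tu(0,x)=u_1(x),& x\in\Omega,
\end{cases}
\end{equation}
for a real function $u$ on an open set $\Omega\subset\R^n$, $n\ge1$. The nonlinearity is $|u|^p$ or $-|u|^{p-1}u$ with a real exponent $p>1$.

Our purpose is to find how fast a solution must decay when nothing is known about its data except a uniform bound on their local energy.

The study of \eqref{eq:ndw} has been guided, since Matsumura \cite{Ma76}, by the comparison with the heat equation
\begin{equation}\label{eq:heat}
\partial_tv-\Delta v=\N(v).
\end{equation}
For $\N(u)=|u|^p$ and small compactly supported data on $\R^n$, Todorova and Yordanov \cite{ToYo01} and Zhang \cite{Zh01} showed that the two equations have the same critical exponent $1+2/n$. For small data decaying like $L^r$ functions with $r\le2$, the exponent becomes $1+2r/n$; see \cite{IkOh02,IkInOkWa19}. Data outside $L^2$ were treated by Narazaki and Nishihara \cite{NaNi08} for $n\le3$. Ikeda, Inui and Wakasugi \cite{IkInWa25} recently reached all dimensions: they obtained small global solutions for $r>2$ and $\N(u)=u^p$ with an integer $p\ge1+2r/n$. They also pointed out that nothing was known about non-$L^2$ data in exterior domains.

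For large data, decay rates have mainly been obtained for the absorbing nonlinearity. The results of \cite{KaNaOn95,IkNiZh06,Wa22} require finite, or weighted finite, energy. Fujiwara and Georgiev \cite{FuGe25} treated a class of slowly decaying nonnegative solutions in one dimension by constructing supersolutions. For focusing damped equations, bounds for global solutions of finite energy are discussed by Perrin \cite{Pe24}. Without decay in space the total energy is infinite and gives no information. The energy flow in that situation was studied by Gallay and Slijep\v{c}evi\'c \cite{GaSl15}.

For the heat equation much more is known. Let $p_S=\frac{n+2}{n-2}$ if $n\ge3$ and $p_S=\infty$ if $n\le2$. When $1<p<p_S$, every nonnegative solution of $\partial_tv-\Delta v=v^p$ in $(0,T)\times\R^n$ satisfies
\begin{equation}\label{eq:PQS}
\|v(t)\|_{L^\infty}\le C(n,p)\bigl(t^{-\frac1{p-1}}+(T-t)^{-\frac1{p-1}}\bigr),
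\end{equation}
whatever its data. Pol\'a\v{c}ik, Quittner and Souplet \cite{PQS07b} reduced \eqref{eq:PQS} to a Liouville theorem for entire solutions. That theorem was proved for $p<n(n+2)/(n-1)^2$ by Bidaut-V\'eron \cite{BV98}, for $(n-2)p<n$ by Quittner \cite{Qu16}, and finally for all $p<p_S$ by Quittner \cite{Qu21}. These proofs use positivity and parabolic regularity. Equation \eqref{eq:ndw} has no smoothing effect and no scaling invariance, and its fundamental solution is not positive for $n\ge4$. We show that \eqref{eq:PQS} nevertheless has a counterpart for \eqref{eq:ndw} in the whole range $p<p_S$.

Throughout the paper we suppose that
\[
1<p<p_S,\qquad \beta:=\frac1{p-1},
\]
and that one of the following holds.
\begin{itemize}
\item[(A)] $\N(u)=|u|^p$ and $\Omega=\R^n$.
\item[(B)] $\N(u)=|u|^p$, $n\ge2$, $\Omega$ is an exterior domain with $C^2$ boundary, and
\begin{equation}\label{eq:LE}
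-\Delta W=W^p\ \text{ in }\Omega,\qquad W=0\ \text{ on }\partial\Omega
\end{equation}
has no positive solution.
\item[(C)] $\N(u)=-|u|^{p-1}u$ and $\Omega$ is an arbitrary open set.
\end{itemize}
Functions on $\Omega$ are always extended by zero. We put
\[
F(u)=\frac{u\N(u)}{p+1},\qquad e=\frac12u_t^2+\frac12|\nabla u|^2-F(u).
\]
Let $I$ be an interval and $B$ a ball or $\R^n$. We call $u$ a \emph{solution in} $I\times B$ if
\begin{itemize}
\item $\theta u\in C(I;H^1_0(\Omega))\cap C^1(I;L^2(\Omega))$ for all $\theta\in C_0^\infty(B)$;
\item the equation holds in the sense of distributions in $I\times(B\cap\Omega)$;
\item the local energy identity
\begin{equation}\label{eq:energy}
\partial_te-\dv(u_t\nabla u)+u_t^2=0
\end{equation}
holds in the sense of distributions in $I\times B$.
\end{itemize}
The size of a solution is measured by the uniformly local norm
\[
\|(f,g)\|_{\uloc}=\sup_{x\in\R^n}\Bigl(\int_{B_1(x)}\bigl(|\nabla f|^2+f^2+g^2\bigr)\Bigr)^{1/2}.
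\]
On $\R^n$, the local theory of \cite{GiVe85} and finite propagation speed provide a solution in this sense for all data of finite norm. On a general $\Omega$, semigroup theory does so when $(n-2)p\le n$. The proofs below do not use these facts.

The first theorem is the universal estimate.

\begin{theorem}\label{thm:main}
There is a constant $C$, depending only on $n$ and $p$ (and on $\Omega$ in case {\rm(B)}), with the following property. Let $T\in(0,\infty]$, and let $u$ be a solution in $[0,T)\times\R^n$ with $A:=\|(u_0,u_1)\|_{\uloc}<\infty$. Then
\begin{equation}\label{eq:main}
\|(u,u_t)(t)\|_{\uloc}\le C\bigl(t^{-\frac1{p-1}}+(T-t)^{-\frac1{p-1}}\bigr)
\end{equation}
whenever $C\log(2+A)\le t\le T-C$. In particular, every global solution satisfies $\|(u,u_t)(t)\|_{\uloc}\le Ct^{-1/(p-1)}$ for $t\ge C\log(2+A)$.
\end{theorem}

\begin{remark}\label{rem:main}
{\rm(i)} The range of $p$ is optimal in case {\rm(A)}. For $p\ge p_S$ there are bounded positive stationary solutions on $\R^n$ \cite[Section 9]{QS19}. Thus all global solutions with $A<\infty$ tend to zero if and only if $p<p_S$.

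{\rm(ii)} The condition on \eqref{eq:LE} in {\rm(B)} is necessary. It holds for every obstacle if $(n-2)p\le n$, and for all $p<p_S$ if the obstacle is star-shaped.

{\rm(iii)} The rate $t^{-1/(p-1)}$ and the order $\log(2+A)$ of the waiting time cannot be improved. Assertions {\rm(ii)} and {\rm(iii)} are verified in Appendix \ref{app}.

{\rm(iv)} The data may be of any size in $W^{1,r}\times L^r$ with $2\le r\le\infty$. They may also be periodic, or belong to the class of \cite{IkInWa25} with regularity index $s\ge1$. The theorem covers $u^p$ for even $p<p_S$, and nonnegative solutions for $\N(u)=|u|^{p-1}u$. For the latter nonlinearity it fails without a sign condition, because there are periodic stationary solutions. We do not address the small data existence problem for general powers raised in \cite{IkInWa25}.
\end{remark}

The second theorem is the hyperbolic counterpart of the Liouville theorem of \cite{Qu21}. For $\N(u)=|u|^p$ on $\R^n$, the test function method of \cite{Zh01} gives such a statement only for $p\le1+2/n$.

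\begin{theorem}\label{thm:liou}
There is $c>0$, with the same dependence as $C$, such that the following holds. If $u$ is a solution in $\R\times\R^n$ and $\|(u,u_t)(t_j)\|_{\uloc}\le e^{c|t_j|}$ for some sequence $t_j\to-\infty$, then $u\equiv0$.
\end{theorem}

The third theorem says that every global solution eventually follows the nonlinear heat equation, uniformly in space and with an error smaller than the universal rate.

\begin{theorem}\label{thm:diff}
Let $\Omega=\R^n$, and let $u$ be a global solution with $\|(u_0,u_1)\|_{\uloc}<\infty$. Put $\bar u(t,x)=\fint_{B_1(x)}u(t)$, and let $v^S$ be the bounded solution of \eqref{eq:heat} with $v^S(S)=\bar u(S)$. Then for every $\Lambda>1$, $v^S$ exists on $[S,\Lambda S]$ when $S$ is large, and
\[
\lim_{S\to\infty}S^{\frac2{p-1}}\sup_{S\le t\le\Lambda S}\ \sup_{x\in\R^n}\int_{B_1(x)}\bigl(|u-v^S|^2+|\nabla u|^2+u_t^2\bigr)(t)=0.
\]
\end{theorem}

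\begin{remark}
For the absorbing nonlinearity, comparison gives $|v^S(t)|\le\beta^\beta(t-S)^{-\beta}$. Taking $t=\Lambda S$ with $\Lambda$ large, we obtain the constant of the heat equation:
$\limsup_{t\to\infty}t^\beta\|\bar u(t)\|_{L^\infty}\le(p-1)^{-1/(p-1)}$.
\end{remark}

Let us describe the proof. The energy identity bounds the dissipation $\int u_t^2$ on a cylinder of radius $R$ essentially by $R^{-2}\int|u|^{p+1}$. The main point is a converse inequality, which bounds $\int\min\{|u|^{2p},|u|^{p+1}\}$ by the dissipation. It follows from a pointwise estimate (Lemma \ref{lem:point}): if $u_t$ is small near a point at the scale set by the maximal function of $u$, then $u$ is much smaller there than its maximal function. Together, the two inequalities bound the dissipation by $CR^{n+2-4p/(p-1)}$. The exponent is negative exactly when $p<p_S$. A weighted energy estimate then converts this into \eqref{eq:main}.

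Several ingredients come from other problems. The integral bound has the form of the one obtained in \cite{BV98} for \eqref{eq:heat} by a Bochner-type identity. Comparing a solution with a stationary one where its time derivative is small is the idea of \cite{Qu16,Qu21}. We use only the elliptic Liouville theorems, not the parabolic one. The use of maximal functions goes back to Hedberg \cite{He72}, the choice of a point in Proposition \ref{prop:local} to \cite{PQS07a}, and the backward heat kernel as a weight to \cite{GiKo85}. Lemma \ref{lem:apriori} is a localized form of the virial argument of Levine \cite{Le74}.

Section \ref{sec:pre} proves the converse inequality. Section \ref{sec:local} derives a universal estimate on a cylinder, and Section \ref{sec:proofs} deduces the three theorems.

\subsection{Notations}
Constants $C$ and $c$ have the dependence stated in Theorem \ref{thm:main}, and further dependence is shown by a subscript. We write $\fint$ for an average, $f^\pm=\max\{\pm f,0\}$, $\langle x\rangle=\sqrt{1+|x|^2}$, and
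\[
P=\partial_t^2+\partial_t-\Delta,\qquad P^*=\partial_t^2-\partial_t-\Delta,\qquad \E=u_t^2+|\nabla u|^2+|u|^{p+1}.
\]
The condition $p<p_S$ is equivalent to
\[
\kappa:=2\beta+1-\frac n2>0,\qquad\text{and we note that}\quad n+2-4p\beta=-2\kappa .
\]
It also allows us to fix $q$ with
\[
\max\Bigl\{p,\frac{n(p-1)}2\Bigr\}<q<p+1 .
\]

Our cylinders have hyperbolic proportions when they are small and parabolic proportions when they are large. For $z=(t,x)$ and $r>0$ we set
\[
\tau(r)=\max\{r,r^2\},\qquad Q_r(z)=(t-\tau(r),t+\tau(r))\times B_r(x).
\]
These are the balls of the metric
\[
\mathrm d(z,z')=\max\bigl\{|x-x'|,\ \min\{|t-t'|,|t-t'|^{1/2}\}\bigr\}.
\]
We have $\tau(r+d)\ge\tau(r)+\tau(d)$ and $|Q_{2r}|\le2^{n+2}|Q_r|$. Cylinders written without a center are concentric. In local statements, $u$ is assumed to be a solution near the closure of every cylinder that occurs. We put
\[
\M_\rho g(z)=\sup_{0<r\le\rho}\fint_{Q_r(z)}|g|,\qquad \M g=\sup_{\rho>0}\M_\rho g .
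\]
Finally, we define
\[
\Psi(\lambda)=\min\{|\lambda|^p,|\lambda|^{(p+1)/2}\},\qquad \Phi(\lambda)=\Psi(\lambda)^2=\min\{|\lambda|^{2p},|\lambda|^{p+1}\},
\]
so that $\Psi(r^{-2\beta})=r^{-2\beta}/\tau(r)$.

\subsection{Basic facts}
We use the following results.
\begin{enumerate}
\item\label{f:max} $\M$ is bounded on $L^s(\R^{1+n})$ for $1<s<\infty$ (\cite[Chapter I]{St93}).
\item\label{f:GS} For $1<p<p_S$, a nonnegative classical solution of $-\Delta W=W^p$ in $\R^n$, or in a half-space with zero boundary values, vanishes identically (\cite{GiSp81a,GiSp81b}, \cite[Theorems 8.1 and 8.2]{QS19}).
\item\label{f:Br} If $0\le W\in L^p_{\loc}(\R^n)$ and $\Delta W\ge W^p$ in the sense of distributions, then $W=0$ (\cite{Br84}).
\item\label{f:PQS} For $1<p<p_S$, a nonnegative classical solution of $-\Delta W=W^p$ in a domain $D\ne\R^n$ satisfies $W+|\nabla W|^{2/(p+1)}\le C\dist(x,\partial D)^{-2\beta}$ (\cite{PQS07a}).
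\item\label{f:Kato} (Kato's inequality) Suppose that $\theta V\in H^1_0(\Omega)$ for all $\theta\in C_0^\infty(B)$, and that $-\Delta V=g$ in $B\cap\Omega$ with $g\in L^{(p+1)/p}_{\loc}(B)$. Then
\[
-\Delta V^\pm\le\pm g\,1_{\{\pm V>0\}}\quad\text{in all of }B.
\]
To see this, test the equation with $\theta\min\{V^\pm/\eta,1\}$, where $\theta\ge0$, and let $\eta\to0$.
\end{enumerate}

\section{Preliminaries}\label{sec:pre}

Let $\sigma(u)=|u|$ in cases (A) and (B), and $\sigma(u)=-u$ in case (C). Then $\sigma(u)\N(u)=|u|^{p+1}$. Let $\Gamma(u)$ be either $u$ or $\sigma(u)$. For a test function $\varphi$, the function $\varphi\Gamma(u)$ belongs to $L^\infty_tH^1_0(\Omega)\cap W^{1,\infty}_tL^2$. Since $H^1\subset L^{p+1}$, we may test the equation with it. This gives
\begin{equation}\label{eq:virial}
\frac12P\bigl(u\Gamma(u)\bigr)=\Gamma'(u)\bigl(u_t^2-|\nabla u|^2\bigr)+\Gamma(u)\N(u)
\end{equation}
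in the sense of distributions, also across $\partial\Omega$. Here $|\Gamma'|\le1$.

\begin{lemma}\label{lem:cacc}
For $r>0$ and $d\ge1$,
\begin{align}
\int_{Q_r}u_t^2&\le Cd^{-2}\int_{Q_{r+d}}\E,\label{eq:cacc1}\\
\int_{Q_r}\E&\le C\int_{Q_{r+d}}\bigl(u_t^2+|u|^{p+1}+d^{-2}u^2\bigr).\label{eq:cacc2}
\end{align}
\end{lemma}

\begin{proof}
The time intervals of the two cylinders differ by at least $d^2$ at each end. Hence there is a cut-off function $\varphi\ge0$, supported in $Q_{r+d}$ and equal to $1$ on $Q_r$, with
\[
|\varphi_t|+|P^*\varphi|\le Cd^{-2},\qquad |\nabla\varphi|^2\le Cd^{-2}\varphi .
\]
By \eqref{eq:energy},
\[
\int\varphi u_t^2=\int\varphi_te-\int u_t\nabla u\cdot\nabla\varphi\le\frac12\int\varphi u_t^2+Cd^{-2}\int_{Q_{r+d}}\E,
\]
which gives \eqref{eq:cacc1}. Testing \eqref{eq:virial} for $\Gamma(u)=u$ with $\varphi$ gives \eqref{eq:cacc2}.
\end{proof}

The next lemma regards $u$ as an approximate solution of the stationary problem, with an error measured by $u_t$. We fix $0\le\chi\in C_0^\infty(-1,1)$ with $\int\chi=1$.

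\begin{lemma}\label{lem:mean}
At every Lebesgue point $z$ of $u$, and for every $\rho>0$,
\[
|u(z)|\le\fint_{Q_\rho(z)}|u|+C\rho^2\M_\rho(|u|^p)(z)+C\tau(\rho)\M_\rho(u_t)(z).
\]
\end{lemma}

\begin{proof}
Let $z=0$ and $r\le\rho$, and put $V(x)=\int\chi(s)u(\tau(r)s,x)\,ds$. Then $-\Delta V=g$ in $B_r\cap\Omega$, where
\[
g=\int\Bigl[\chi(s)\bigl(\N(u)-u_t\bigr)+\tau(r)^{-1}\chi'(s)u_t\Bigr](\tau(r)s,\cdot)\,ds .
\]
Since $r^2+r^2/\tau(r)\le2\tau(r)$, we have
\[
r^2\fint_{B_r}|g|+\fint_{Q_r}|u-V|\le C\fint_{Q_r}\bigl(r^2|u|^p+\tau(r)|u_t|\bigr).
\]
By Kato's inequality, $U=|V|$ satisfies $-\Delta U\le|g|$ in $B_r$. After mollification we may apply the formula
\[
\frac d{ds}\fint_{B_s}U=\frac1{2s}\fint_{B_s}(s^2-|x|^2)\Delta U,
\]
and we find $\fint_{B_{r/2}}U\le\fint_{B_r}U+Cr^2\fint_{B_r}|g|$. Therefore
\[
\fint_{Q_{r/2}}|u|\le\fint_{Q_r}|u|+C\fint_{Q_r}\bigl(r^2|u|^p+\tau(r)|u_t|\bigr).
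\]
Sum this over $r=2^{-k}\rho$, $k\ge0$, using $\tau(2^{-k}\rho)\le2^{-k}\tau(\rho)$.
\end{proof}

We now come to the key pointwise estimate. It is the only step that uses the elliptic Liouville theorems and the assumptions on $\Omega$.

\begin{lemma}\label{lem:point}
For every $\varepsilon>0$ there is $\delta\in(0,1)$ with the following property. If $z$ is a Lebesgue point of $u$, $r>0$, and
\[
\M_{r/\delta}(|u|^q)(z)\le r^{-2\beta q},\qquad \M_{r/\delta}(u_t)(z)\le\delta\,\Psi(r^{-2\beta}),
\]
then $|u(z)|\le\varepsilon r^{-2\beta}$.
\end{lemma}

\begin{proof}
Suppose that the assertion fails for some $\varepsilon$. Then there are $\delta_j\to0$, solutions $u_j$, points $z_j=(t_j,x_j)$ and radii $r_j$ which satisfy the hypotheses and $|u_j(z_j)|>\varepsilon r_j^{-2\beta}$. In case (C) we allow $\Omega$ to depend on $j$.

\smallskip\noindent\textbf{(Step 1)} We first extract a stationary limit. Put
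\[
v_j(t,x)=r_j^{2\beta}u_j\bigl(t_j+\tau(r_j)t,\,x_j+r_jx\bigr),\qquad \Omega_j=r_j^{-1}(\Omega-x_j).
\]
For $x\in\Omega_j$ we have
\[
a_j\partial_t^2v_j+b_j\partial_tv_j-\Delta v_j=\N(v_j),\qquad a_j=\frac{r_j^2}{\tau(r_j)^2}\le1,\quad b_j=\frac{r_j^2}{\tau(r_j)}\le1 .
\]
The cylinder $Q_{\Lambda r_j}(z_j)$ becomes $(-\Lambda_j,\Lambda_j)\times B_\Lambda$, where $\Lambda_j$ lies between $\Lambda$ and $\Lambda^2$. The hypotheses thus show that $v_j$ is bounded in $L^q_{\loc}(\R^{1+n})$ and that $\partial_tv_j\to0$ in $L^1_{\loc}(\R^{1+n})$.

Let $V_j=\int\chi(t)v_j\,dt$. Then $v_j-V_j\to0$ in $L^1_{\loc}$, and also in $L^p_{\loc}$ because $q>p$. Averaging the equation in $t$, we obtain
\[
-\Delta V_j=\N(V_j)+h_j\ \text{ in }\Omega_j,\qquad h_j\to0\ \text{ in }L^1_{\loc}(\R^n).
\]
In all three cases $\N(\lambda)=|\lambda|^p$ for $\lambda\le0$. Kato's inequality therefore gives, on any fixed ball of $\R^n$ and for large $j$,
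\[
-\Delta V_j^+\le\N(V_j^+)+|h_j|,\qquad -\Delta V_j^-\le-(V_j^-)^p+|h_j| .
\]
The functions $V_j^\pm$ and the right-hand sides are bounded in $L^1_{\loc}$. Hence $\Delta V_j^\pm$ are locally bounded measures, and $V_j^\pm$ are precompact in $L^1_{\loc}$. Along a subsequence, $v_j\to W$ in $L^p_{\loc}(\R^{1+n})$, where $W=W(x)\in L^q_{\loc}(\R^n)$ satisfies
\[
-\Delta W^+\le\N(W^+),\qquad \Delta W^-\ge(W^-)^p\qquad\text{in }\R^n .
\]

\smallskip\noindent\textbf{(Step 2)} We show that $W=0$. Fact \eqref{f:Br} gives $W^-=0$. In case (C) it also gives $W^+=0$.

In cases (A) and (B) we have $W\ge0$ and $-\Delta W\le W^p$ in $\R^n$. On any ball, $W$ is then the sum of a subharmonic function and the Newtonian potential of $W^p$. Thus $W\in L^s_{\loc}$ with $s\ge q$ implies $W\in L^{\tilde s}_{\loc}$ whenever $1/\tilde s>p/s-2/n$. Since $q>n(p-1)/2$, finitely many iterations show that $W$ is locally bounded. By the Caccioppoli inequality for subsolutions, $W\in H^1_{\loc}(\R^n)$.

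In case (A), $W$ solves $-\Delta W=W^p$ in $\R^n$, and Fact \eqref{f:GS} applies. In case (B) we have $x_j\in\overline\Omega$. After passing to a subsequence, one of the following occurs.
\begin{itemize}
\item $\dist(x_j,\partial\Omega)/r_j\to\infty$. Then $W$ solves the equation in $\R^n$.
\item This ratio is bounded and $r_j\to\infty$. Then $W$ solves the equation outside one point. The singularity is removable, since $W$ is locally bounded and $n\ge2$.
\item The ratio is bounded and $r_j$ has a finite limit. Then $\Omega_j$ converges to a half-space if the limit is zero, and to a translated and dilated copy of $\Omega$ otherwise. The function $W$ solves the equation in the limit domain and vanishes outside it. As $W\in H^1_{\loc}(\R^n)$, it has zero boundary values.
\end{itemize}
By elliptic regularity $W$ is a classical solution in each case. Fact \eqref{f:GS}, or the assumption on \eqref{eq:LE} together with the strong maximum principle, gives $W=0$.

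\smallskip\noindent\textbf{(Step 3)} Fix $\rho\in(0,1)$ and apply Lemma \ref{lem:mean} with radius $\rho r_j$. By H\"older's inequality and the hypotheses,
\[
\varepsilon<r_j^{2\beta}|u_j(z_j)|\le C\rho^{-n-2}\int_{(-1,1)\times B_1}|v_j|+C\rho^2+C\delta_j .
\]
Letting $j\to\infty$ and then $\rho\to0$, we reach a contradiction.
\end{proof}

Integrating the pointwise estimate gives the converse inequality announced in the introduction.

\begin{proposition}\label{prop:coer}
For $\varepsilon>0$, $r>0$ and $d\ge1$,
\[
\int_{Q_r}\Phi(u)\le\varepsilon\int_{Q_{r+d}}\Phi(u)+C_\varepsilon\int_{Q_{r+d}}u_t^2+C_\varepsilon d^{-4p\beta}|Q_r| .
\]
\end{proposition}

\begin{proof}
We may assume $\varepsilon<1$. Let $\delta$ be given by Lemma \ref{lem:point}. Let $z\in Q_r$ be a Lebesgue point of $u$, and put $H=(\M_d(|u|^q)(z))^{1/q}$, so that $|u(z)|\le H$. We claim that
\begin{equation}\label{eq:point}
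\Phi(u(z))\le\varepsilon\Phi(H)+C_\varepsilon\bigl(\M_d(u_t)(z)\bigr)^2+C_\varepsilon d^{-4p\beta}.
\end{equation}
We may assume $0<H<\infty$, and we define $\rho$ by $\rho^{-2\beta}=H$.
\begin{itemize}
\item If $\rho/\delta>d$, then $\Phi(H)\le H^{2p}\le(\delta d)^{-4p\beta}$.
\item If $\M_d(u_t)(z)>\delta\Psi(H)$, then $\Phi(H)\le\delta^{-2}(\M_d(u_t)(z))^2$.
\item Otherwise Lemma \ref{lem:point} gives $|u(z)|\le\varepsilon H$, and $\Phi(\varepsilon H)\le\varepsilon\Phi(H)$.
\end{itemize}
This proves \eqref{eq:point}.

Let $g_1$ and $g_2$ be the restrictions of $|u|^q$ to $Q_{r+d}\cap\{|u|\le1\}$ and $Q_{r+d}\cap\{|u|>1\}$. On $Q_r$ we have $H^q\le\M g_1+\M g_2$, and hence
\[
\Phi(H)\le C(\M g_1)^{2p/q}+C(\M g_2)^{(p+1)/q}.
\]
Both exponents exceed $1$. Fact \eqref{f:max} therefore gives $\int_{Q_r}\Phi(H)\le C\int_{Q_{r+d}}\Phi(u)$, and likewise $\int_{Q_r}(\M_du_t)^2\le C\int_{Q_{r+d}}u_t^2$. Integrate \eqref{eq:point} and rename $\varepsilon$.
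\end{proof}

\section{Universal estimates on cylinders}\label{sec:local}

We begin with the integral estimate.

\begin{proposition}\label{prop:int}
There is $c_0>0$ such that, for all $R\ge1$,
\[
\int_{Q_{R/2}}\bigl(u_t^2+\Phi(u)\bigr)\le CR^{-2\kappa}+Ce^{-2c_0R}\int_{Q_R}\E .
\]
\end{proposition}

\begin{proof}
Put $Y(r)=\int_{Q_r}(u_t^2+\Phi(u))$. For every $\eta>0$ there is $d_\eta\ge1$ such that
\begin{equation}\label{eq:young}
d^{-2}|u|^{p+1}+d^{-4}u^2\le\eta\,\Phi(u)+C_\eta d^{-4p\beta}\qquad(d\ge d_\eta).
\end{equation}
This is Young's inequality where $|u|\le1$. Where $|u|>1$, the left-hand side is at most $2d^{-2}\Phi(u)$. By Lemma \ref{lem:cacc} and \eqref{eq:young}, for $d$ large in terms of $\eta$,
\begin{align*}
\int_{Q_{r+d}}u_t^2&\le Cd^{-2}\int_{Q_{r+3d}}\bigl(u_t^2+|u|^{p+1}+d^{-2}u^2\bigr)\\
&\le C\eta\,Y(r+3d)+C_\eta d^{-4p\beta}|Q_{r+3d}| .
\end{align*}
Let $\vartheta=2^{-4p\beta-1}$. We apply Proposition \ref{prop:coer} with $\varepsilon=\vartheta/2$ and then take $\eta$ small. This gives $d_*\ge1$ such that
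\[
Y(r)\le\vartheta\,Y(r+3d)+Cd^{-4p\beta}|Q_{r+3d}|\qquad(d\ge d_*).
\]
Set
\[
r_0=R/2,\qquad d_k=\max\{2^{-k}R/24,\ d_*\},\qquad r_{k+1}=r_k+3d_k,
\]
and let $K=\lfloor R/(12d_*)\rfloor$. Then $r_K\le R$, and iteration yields
\[
Y(R/2)\le\vartheta^KY(R)+CR^{n+2-4p\beta}\sum_{k\ge0}\bigl(2^{4p\beta}\vartheta\bigr)^k .
\]
Since $Y(R)\le\int_{Q_R}\E$ and $n+2-4p\beta=-2\kappa$, the proof is complete.
\end{proof}

To pass from averages over large cylinders to a ball of fixed size at a fixed time, we need two energy estimates. For $L\ge1$ and $b\in\R$ we put
\[
m_b(t,x)^2=\fint_{B_L(x)}\bigl(u_t^2+|\nabla u|^2+(u-b)^2\bigr)(t),\qquad m=m_0 .
\]
These are continuous functions of $(t,x)$.

\begin{lemma}\label{lem:kernel}
For every $\varepsilon>0$ there are $L\ge1$ and $C_1>0$ with the following property. Let $\rho\ge2L$, and let $u$ be a solution near the closure of $Q_{2\rho}(z_0)$. Assume that $b=0$ or $\Omega=\R^n$. If $m_b\le M$ in $Q_\rho(z_0)$, then
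\[
m_b(z_0)^2\le\varepsilon M^2+C_1\rho^2(M+|b|)^{p+1}+C_1\fint_{Q_\rho(z_0)}\bigl(\E+(u-b)^2\bigr).
\]
\end{lemma}

\begin{proof}
In this proof $C$ and $c$ do not depend on $L$. Let $z_0=0$ and $w=u-b$, and put $\mathcal G=2e+wu_t+\frac12w^2$. The quadratic part of $\mathcal G$ is comparable to $u_t^2+|\nabla u|^2+w^2$. By \eqref{eq:energy}, \eqref{eq:virial} and, if $b\ne0$, the equation itself,
\[
\partial_t\mathcal G=2\dv(u_t\nabla u)+\frac12\Delta w^2-u_t^2-|\nabla u|^2+w\N(u).
\]

Let $\omega_0(x)=c_nL^{-n}e^{-\langle x/L\rangle}$ have integral $1$, and let $G_s$ be the heat kernel. For $t=-s<0$ we put $\omega(t)=G_s*\omega_0$. Then
\[
\omega_t+\Delta\omega=0,\qquad |\nabla\omega|\le L^{-1}\omega,\qquad |\omega_t|\le CL^{-2}\omega .
\]
Let $\zeta=\xi^2\omega$, where $\xi(x)$ is a standard cut-off function supported in $B_\rho$ and equal to $1$ on $B_{\rho/2}$. We have
\begin{align*}
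\frac d{dt}\int\zeta\mathcal G=\int\Bigl[&\zeta_t(2e+wu_t)+\frac12(\zeta_t+\Delta\zeta)w^2-2u_t\nabla u\cdot\nabla\zeta\\
&-\zeta(u_t^2+|\nabla u|^2)+\zeta w\N(u)\Bigr].
\end{align*}
For large $L$, the terms $\zeta_t(u_t^2+|\nabla u|^2)$ and $2\xi^2u_t\nabla u\cdot\nabla\omega$ are absorbed by half of the negative term. We apply Young's inequality to $\zeta_twu_t$ and to $4\xi\omega u_t\nabla u\cdot\nabla\xi$, and obtain
\[
\frac d{dt}\int\zeta\mathcal G\le C\int_{B_\rho}\Bigl[\Bigl(\frac{\omega_t^2}\omega+\frac{|\nabla\omega|}\rho+\frac\omega{\rho^2}\Bigr)w^2+\frac\omega{\rho^2}|\nabla u|^2+\omega\bigl(|u|^{p+1}+|b|^{p+1}\bigr)\Bigr].
\]

For $g,k\ge0$, a covering of $B_\rho$ by balls of radius $L$ shows that
\[
\int_{B_\rho}(k*\omega_0)\,g\le C\|k\|_{L^1}\sup_{y\in B_\rho}\fint_{B_L(y)}g .
\]
We use this together with the following bounds. First, $|\nabla\omega|\le|\nabla G_s|*\omega_0$ and $\|\nabla G_s\|_{L^1}=Cs^{-1/2}$. Second, by the Cauchy--Schwarz inequality,
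\[
\frac{\omega_t^2}\omega\le\min\Bigl\{CL^{-4}\omega,\ \frac{(\Delta G_s)^2}{G_s}*\omega_0\Bigr\},\qquad\Bigl\|\frac{(\Delta G_s)^2}{G_s}\Bigr\|_{L^1}=Cs^{-2}.
\]
Third, $\fint_{B_L(y)}|u|^{p+1}\le C_L(M+|b|)^{p+1}$ by the Sobolev inequality. For $0<s<\rho^2$ we conclude that
\[
\frac d{dt}\int\zeta\mathcal G\le CM^2\bigl(\min\{L^{-4},s^{-2}\}+\rho^{-1}s^{-1/2}+\rho^{-2}\bigr)+C_L(M+|b|)^{p+1}.
\]

Let $s_0=(\rho/2L)^2$. The integral of the first bracket over $0<s<s_0$ is at most $C/L$. At $t=0$ we have
\[
\int\zeta\mathcal G\ge c\,m_b(0)^2-C_L(M+|b|)^{p+1}.
\]
For $s_0/2<s<s_0$ we have $\zeta|\mathcal G|\le C_L\rho^{-n}1_{B_\rho}(\E+w^2)$. Integrate from $-s$ to $0$, average over these $s$, and choose $L$ large.
\end{proof}

From now on we fix $L$ and $C_1$ corresponding to $\varepsilon=\varepsilon_0:=2^{-4\beta-2}$.

\begin{lemma}\label{lem:small}
There is $\delta_0>0$ such that $\delta:=\int_{Q_{2L}(z)}(\E+u^2)\le\delta_0$ implies $m(z)^2\le C\delta$.
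\end{lemma}

\begin{proof}
Let $z=0$. Choose $t'\in(-1,0)$ with $\int_{B_{2L}}(\E+u^2)(t')\le\delta$. By Lebesgue's differentiation theorem, there is also $\rho\in(L,2L)$ with
\[
\lim_{h\downarrow0}\frac1h\int_{-1}^0\int_{B_{\rho+h}\setminus B_\rho}\E\le\delta .
\]
Test \eqref{eq:energy} with the radial function which is $1$ on $B_\rho$, vanishes outside $B_{\rho+h}$ and is linear in $|x|$ in between. Letting $h\to0$, we get $\int_{B_\rho}e(t)\le C\delta$ for $t'\le t\le0$. For the same $t$, integration of $u_t$ gives $\int_{B_\rho}u(t)^2\le4\delta$.

By the Sobolev inequality on $B_\rho$, the continuous function
\[
X(t)=\int_{B_\rho}\bigl(u_t^2+|\nabla u|^2+u^2\bigr)(t)
\]
therefore satisfies $X\le C\delta+CX^{(p+1)/2}$ on $[t',0]$, and $X(t')\le\delta$. If $\delta_0$ is small, continuity gives $X(0)\le2C\delta$.
\end{proof}

The next proposition is the local form of Theorem \ref{thm:main}. In case (A) it only requires the equation to hold near the cylinder. It is therefore an interior estimate in any domain, with any boundary condition.

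\begin{proposition}\label{prop:local}
There is $R_0$ such that, if $R\ge R_0$ and $\int_{Q_R(z_0)}\E\le e^{c_0R}$, then
\begin{equation}\label{eq:local}
m(z_0)\le CR^{-2\beta},\qquad \fint_{Q_{R/4}(z_0)}\bigl(\E+R^2u_t^2\bigr)\le CR^{-4\beta-2}.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{(Step 1)} Proposition \ref{prop:int} gives
\[
\int_{Q_{R/2}(z_0)}\bigl(u_t^2+\Phi(u)\bigr)\le CR^{-2\kappa}.
\]
The second estimate in \eqref{eq:local} follows from this, \eqref{eq:cacc2} and \eqref{eq:young}, with $r=d=R/4$ and $\eta=1$.

Now let $r\ge1$ and $Q_{2r}(z)\subset Q_{R/2}(z_0)$. Then
\[
\fint_{Q_{2r}(z)}\bigl(u_t^2+\Phi(u)\bigr)\le Cr^{-4p\beta}(r/R)^{2\kappa}\le C .
\]
We have $u^2+|u|^{p+1}\le2\Phi(u)^{1/p}+2\Phi(u)$. Hence H\"older's inequality and \eqref{eq:cacc2} give
\begin{equation}\label{eq:morrey}
\fint_{Q_r(z)}(\E+u^2)\le Cr^{-4\beta}(r/R)^{2\kappa/p}.
\end{equation}
Take $r=2L$ and apply Lemma \ref{lem:small}. For large $R$ we obtain $m\le CR^{-\kappa/p}$ on the closure of $Q_{R/4}(z_0)$.

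\smallskip\noindent\textbf{(Step 2)} Let $J$ be the maximum of $(R/4-\mathrm d(z,z_0))^{2\beta}m(z)$ on this closure, and let $z_1$ be a point where it is attained. Since $J\ge(R/4)^{2\beta}m(z_0)$, it suffices to prove $J\le C$. We may assume $J>0$.

Put $d_1=R/4-\mathrm d(z_1,z_0)$ and $M=2^{2\beta}m(z_1)$. By maximality, $m\le M$ in $Q_{d_1/2}(z_1)$. Define $\rho$ by $C_1\rho^2M^{p-1}=\varepsilon_0$, so that
\[
\rho=c\,m(z_1)^{-1/(2\beta)}=c\,d_1J^{-1/(2\beta)} .
\]
By Step 1, $\rho\ge2L$ if $R_0$ is large. If $\rho>d_1/2$, then $J\le C$. Otherwise Lemma \ref{lem:kernel} and \eqref{eq:morrey} give
\[
m(z_1)^2\le2\varepsilon_0M^2+C\rho^{-4\beta}(\rho/R)^{2\kappa/p}\le\Bigl(\frac12+CJ^{-\kappa/(p\beta)}\Bigr)m(z_1)^2 .
\]
As $\kappa>0$, we again obtain $J\le C$.
\end{proof}

\section{Decay, Liouville theorem and diffusion phenomenon}\label{sec:proofs}

It remains to verify the weak energy bound assumed in Proposition \ref{prop:local}. The following lemma shows that the existence of a solution for some further time already bounds its energy.

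\begin{lemma}\label{lem:apriori}
Let $\ell\ge1$, and let $u$ be a solution in $[t_0,t_0+3\ell]\times\R^n$. Then, for every $x_0$,
\[
\int_{t_0}^{t_0+\ell}\int_{B_1(x_0)}\E\le C\ell\int_{B_{C\ell}(x_0)}\bigl(1+\E(t_0)\bigr).
\]
\end{lemma}

\begin{proof}
Let $(t_0,x_0)=0$. Put $\mu=\frac{p+1}{p-1}$, $\lambda=\frac1{2\mu}$ and $k=2\mu+2$, and define
\[
\psi=\bigl(3\ell-t-\lambda\langle x\rangle\bigr)^+,\qquad \phi=-\partial_t\psi^k=k\psi^{k-1}.
\]
Double integrals are taken over $t>0$. We write $D=\int_{B_{3\ell/\lambda}}(1+\E(0))$. Since $|\nabla\psi^k|\le\lambda\phi$, testing \eqref{eq:energy} with $\psi^k$ gives
\[
\iint\phi e\le C\ell^kD+\frac\lambda2\iint\phi\bigl(u_t^2+|\nabla u|^2\bigr).
\]
The two choices of $\Gamma$ in \eqref{eq:virial} yield
\begin{gather*}
e=\frac{p+3}{2(p+1)}u_t^2+\lambda|\nabla u|^2-\frac{P(u^2)}{2(p+1)},\\
|u|^{p+1}=\frac12P\bigl(u\sigma(u)\bigr)-\sigma'(u)\bigl(u_t^2-|\nabla u|^2\bigr).
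\end{gather*}
We test both identities with $\phi$ and move $P$ onto $\phi$. The terms at $t=0$ are bounded by $C\ell^kD$. Since $\frac{p+3}{2(p+1)}>\lambda$, the first identity and the preceding inequality control $\iint\phi(u_t^2+|\nabla u|^2)$. The second identity then controls $\iint\phi|u|^{p+1}$. We obtain
\[
\iint\phi\,\E\le C\ell^kD+C\iint u^2|P^*\phi| .
\]
Now $|P^*\phi|\le C(\psi^{k-2}+\psi^{k-3})$. By Young's inequality, for any $\varepsilon>0$,
\[
u^2|P^*\phi|\le\varepsilon\phi|u|^{p+1}+C_\varepsilon\bigl(\psi^{k-1-\mu}+\psi^{k-1-2\mu}\bigr).
\]
The last two terms have integral at most $C_\varepsilon\ell^{k+n}\le C_\varepsilon\ell^kD$. Hence $\iint\phi\,\E\le C\ell^kD$. Finally, $\psi\ge\ell$ on $[0,\ell]\times B_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{(Step 1)} We show that the energy falls exponentially to a universal level. Put
\[
Z(t)=\sup_{x\in\R^n}\int_t^{t+1}\int_{B_1(x)}\E .
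\]
Let $R\ge4$ and $\ell_R=1+R^2$, and suppose that $t\ge0$ and $t+7\ell_R<T$. Apply Lemma \ref{lem:apriori} with $\ell=2R^2+1$ and average over $t_0\in[t,t+1]$. Covering $B_R(x)$ by unit balls, we find
\[
\int_{Q_R(t+\ell_R,x)}\E\le CR^{3n+2}\bigl(1+Z(t)\bigr)\qquad\text{for all }x .
\]
We use \eqref{eq:cacc2} with $r=d=1$, the bound $u^2+|u|^{p+1}\le2+2\Phi(u)$, and Proposition \ref{prop:int}. They give
\[
Z(t+\ell_R)\le C+CR^{3n+2}e^{-2c_0R}\bigl(1+Z(t)\bigr).
\]
Fix $R$ so large that the last coefficient is at most $1/2$, and denote this $\ell_R$ by $\ell_*$. Then
\[
Z(t+\ell_*)\le C+\frac12Z(t)\qquad(0\le t<T-7\ell_*).
\]
We may assume $T>7\ell_*$. Lemma \ref{lem:apriori} with $t_0=0$ and the Sobolev inequality give $Z\le C(1+A)^{p+1}$ on $[0,\ell_*]$. By induction,
\[
Z(t)\le C+C\,2^{-t/\ell_*}(1+A)^{p+1}\qquad(0\le t<T-6\ell_*).
\]
Thus there is $C_2$ such that $Z(t)\le C_2$ for $C_2\log(2+A)\le t\le T-C_2$.

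\smallskip\noindent\textbf{(Step 2)} Let $C_3\ge2C_2$ be a large constant, and suppose that $C_3\log(2+A)\le t\le T-C_3$. Put $R^2=\frac12\min\{t,T-t\}$. If $C_3$ is large enough, then $R\ge R_0$, and Step 1 gives
\[
\int_{Q_R(t,x)}\E\le CR^{n+2}\le e^{c_0R}\qquad\text{for all }x .
\]
Proposition \ref{prop:local} yields $m(t,x)\le CR^{-2\beta}$ for all $x$. This is \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liou}]
Let $C$ be the constant of Theorem \ref{thm:main}, and take $c=1/(2C)$. Fix $t\in\R$. For large $j$ we have $C\log(2+e^{c|t_j|})\le t-t_j$. Theorem \ref{thm:main}, with initial time $t_j$ and $T=\infty$, gives
\[
\|(u,u_t)(t)\|_{\uloc}\le C(t-t_j)^{-\beta}.
\]
The right-hand side tends to zero as $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diff}]
\textbf{(Step 1)} Let $\lambda_j\to\infty$ and $x_j\in\R^n$ be arbitrary. Put
\[
\pi_j(t,x)=(\lambda_j^2t,\,x_j+\lambda_jx),\qquad u_j=\lambda_j^{2\beta}\,u\circ\pi_j .
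\]
By Step 2 of the proof of Theorem \ref{thm:main}, both estimates in \eqref{eq:local} hold at every point $(t,x)$ with $t$ large, for $R^2=t/2$. Hence $u_j$ is bounded in $H^1_{\loc}\cap L^{p+1}_{\loc}$ on $(0,\infty)\times\R^n$. A subsequence converges in $L^2_{\loc}\cap L^p_{\loc}$ to a function $v$. Since
\[
\lambda_j^{-2}\partial_t^2u_j+\partial_tu_j-\Delta u_j=\N(u_j),
\]
$v$ solves \eqref{eq:heat}. For fixed $t$ and large $j$, the averages of $u_j(t)^2$ over all balls of radius $1/\lambda_j$ are at most $Ct^{-2\beta}$. Therefore $|v|\le Ct^{-\beta}$, and $v$ is a classical solution.

\smallskip\noindent\textbf{(Step 2)} We improve the convergence. Let $z_j\to z_*\in(0,\infty)\times\R^n$, and put $b_j=\lambda_j^{-2\beta}v(z_*)$. We claim that
\begin{equation}\label{eq:strong}
\lambda_j^{2\beta}\,m_{b_j}(\pi_jz_j)\to0 .
\end{equation}
For small $\rho>0$ define
\[
\Theta(\rho)=\limsup_{j\to\infty}\ \lambda_j^{4\beta}\sup_{Q_{\rho\lambda_j}(\pi_jz_j)}m_{b_j}^2 .
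\]
By Theorem \ref{thm:main}, $\Theta$ is bounded near $\rho=0$. Apply Lemma \ref{lem:kernel} with radius $\rho\lambda_j$ at each point of $Q_{\rho\lambda_j}(\pi_jz_j)$, and multiply by $\lambda_j^{4\beta}$. The contributions are as follows, with constants that may depend on $z_*$.
\begin{itemize}
\item The second term on the right contributes at most $C\rho^2$.
\item The average of $\E$ contributes at most $C_\rho\lambda_j^{-2}$, by \eqref{eq:local}.
\item The average of $(u-b_j)^2$ contributes at most $C\rho^2+o(1)$, because $u_j\to v$ in $L^2_{\loc}$ and $v$ is of class $C^1$.
\end{itemize}
Thus $\Theta(\rho)\le\varepsilon_0\Theta(2\rho)+C\rho^2$. Since $\varepsilon_0<1$, it follows that $\Theta(\rho)\to0$ as $\rho\to0$, which proves \eqref{eq:strong}. In particular, $\lambda_j^{2\beta}\bar u\circ\pi_j\to v$ locally uniformly.

\smallskip\noindent\textbf{(Step 3)} Choose $K$ such that $|\bar u(t,x)|\le Kt^{-\beta}$ for large $t$. For large $S$, let $S'$ be the largest number in $(S,\Lambda S]$ such that $v^S$ exists and $|v^S|\le2KS^{-\beta}$ on $[S,S']$. Take any $S_j\to\infty$, $t_j\in[S_j,S_j']$ and $x_j\in\R^n$. We apply Steps 1 and 2 with $\lambda_j^2=S_j$, and we may assume that $t_j/S_j$ converges.

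The functions $v_j=\lambda_j^{2\beta}v^{S_j}\circ\pi_j$ solve \eqref{eq:heat} and are bounded by $2K$ for $1\le t\le S_j'/S_j$. On this interval put
\[
D_j(t)=\sup_x\langle x\rangle^{-1}|v_j-v|(t,x).
\]
Duhamel's formula gives $D_j(t)\le C_\Lambda D_j(1)+C_\Lambda\int_1^tD_j$, and $D_j(1)\to0$ by Step 2. By Gronwall's inequality, $D_j\to0$ uniformly. Together with \eqref{eq:strong} at $z_j=(t_j/S_j,0)$, this shows that
\[
|v^{S_j}-\bar u|^2(t_j,x_j)+\int_{B_1(x_j)}\bigl(|u-v^{S_j}|^2+|\nabla u|^2+u_t^2\bigr)(t_j)=o(S_j^{-2\beta})
\]
along a subsequence. As the sequences were arbitrary, this estimate holds uniformly on $[S,S']\times\R^n$ as $S\to\infty$. In particular, $|v^S|\le\frac32KS^{-\beta}$ on $[S,S']$ for large $S$. This forces $S'=\Lambda S$ and completes the proof.
\end{proof}

\appendix
\section{Proof of the statements in Remark \ref{rem:main}}\label{app}

\noindent(ii) Let $W$ be a positive solution of \eqref{eq:LE}. By Fact \eqref{f:PQS},
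\[
W=O(|x|^{-2\beta}),\qquad |\nabla W|=O(|x|^{-2\beta-1})\qquad(|x|\to\infty).
\]
Thus $W$ is a global solution of \eqref{eq:ndw} with finite uniformly local norm, and it does not decay in time. This shows that the condition in (B) is necessary.

If $(n-2)p\le n$, the inequality $-\Delta W\ge W^p$ has no positive solution in any exterior domain \cite{BVPo01}. Now let $p<p_S$, and let the obstacle be star-shaped with respect to the origin. In the Pohozaev identity on $\Omega\cap B_R$, the terms on $|x|=R$ are $O(R^{-2\kappa})$. Letting $R\to\infty$, we obtain
\[
\Bigl(\frac n{p+1}-\frac{n-2}2\Bigr)\int_\Omega W^{p+1}=\frac12\int_{\partial\Omega}|\nabla W|^2\,x\cdot\nu\le0,
\]
where $\nu$ is the outward normal of $\Omega$. The coefficient on the left is positive, so no positive solution exists.

\smallskip\noindent(iii) Let $\Omega=\R^n$. Negative solutions independent of $x$ satisfy $y''+y'=|y|^p$ for both nonlinearities. For small $\eta>0$, the region
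\[
\{-\eta\le y<0,\ 0\le y'\le2|y|^p\}
\]
is positively invariant. Solutions starting in it are global and satisfy $|y(t)|\ge ct^{-\beta}$ for large $t$. Hence the rate is optimal.

Next take the data $(0,a\cos Nx_1)$, where $a>0$ and $N$ is a large integer. The linear solution is
\[
a\nu^{-1}e^{-t/2}\sin(\nu t)\cos Nx_1,\qquad \nu=\sqrt{N^2-1/4},
\]
and it is $O(a/N)$ in $L^\infty$. Fix $a$ and $T$, and let $N\to\infty$. By Duhamel's formula on the circle, the nonlinear solution exists on $[0,T]$ and differs from the linear one by $O(N^{-p})$ in the uniformly local norm. Its norm is therefore at least $cae^{-t/2}$ on $[0,T]$, while $A\le Ca$. So \eqref{eq:main} cannot hold before a time of order $\log A$.

\end{document}
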